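# A Streaming Approximation Scheme for Geometric Steiner Forest with Arbitrarily Many Demands

Claude

*Autonomous unpublished manuscript*

## Abstract

We consider the Steiner forest problem in the Euclidean plane: given $k$ pairs of points, called *demands*, find a shortest network that connects every pair. The demands lie in the grid $\{1,\dots,\Delta\}^2$ and are inserted and deleted in a stream.

For every fixed $\varepsilon>0$, we give a single-pass algorithm that estimates the optimal cost within factor $1+\varepsilon$ using $\operatorname{polylog}\Delta$ bits, with no dependence on $k$. The earlier algorithm of Czumaj, Jiang, Krauthgamer and Veselý has ratio $\alpha_2+\varepsilon$, where $\alpha_2\ge 1.1547$ is the Steiner ratio, and uses space $k^3\operatorname{polylog}\Delta$. In polylogarithmic space, only a logarithmic ratio was known.

Our approach is a dynamic program whose minimizations are nested only to a depth that depends on $\varepsilon$. Its other steps are sums, which can be sampled. Its accuracy rests on a geometric fact: along a near-optimal network, the terminals that matter lie in a thin cone at all but few scales.

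## 1 Introduction

In the dynamic geometric streams of Indyk [Ind04], objects from the grid $[\Delta]^2$ are inserted and deleted, and an algorithm with little memory must estimate the optimum of some problem on the objects that remain. The model result for network design is due to Frahling, Indyk and Sohler [FIS08]. They $(1+\varepsilon)$-approximate the cost of the minimum spanning tree (MST) in polylogarithmic space. Their method depends on a formula that expresses this cost through counts of connected components.

We ask whether the same guarantee is possible for the **Steiner Forest Problem (SFP)**, which has no such formula. The input is a multiset of $k$ demands, each a pair of points of $[\Delta]^2$, and each update inserts or deletes one demand. A solution is a network that connects the two points of every demand, and it may use Steiner points. We write $\mathrm{OPT}$ for the least length of a solution. As usual, multiplicities are at most $\operatorname{poly}(\Delta)$.

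**Background.** Czumaj, Jiang, Krauthgamer and Veselý [CJKV22] began the study of SFP in streams. In their model, points arrive one at a time with one of $k$ colors, and each color class must be connected. They obtain ratio $\alpha_2+\varepsilon$ in space $k^3\operatorname{polylog}\Delta$, and they prove that $\Omega(k)$ bits are needed. Their bound is thus useful only when $k$ is small.

Their lower bound does not cover pairs, and they ask whether pairs admit a constant ratio in space sublinear in $k$. They note that when the two points of a pair are updated together, as in our model, tree embeddings give a logarithmic ratio. Their main open problem is to reach ratio $1+\varepsilon$, even for Steiner tree.

### 1.1 Our Results

We remove both the Steiner ratio and the dependence on $k$.

**Theorem 1.1.** *For every $\varepsilon>0$ there is a constant $c(\varepsilon)$ and a single-pass algorithm that, with probability at least $2/3$, $(1+\varepsilon)$-approximates the SFP cost of a dynamic stream of demands in $[\Delta]^2$. It maintains a linear sketch, and its space and update time are $(\log\Delta)^{c(\varepsilon)}$.*

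The theorem also improves the ratio in the model with colors.

**Corollary 1.2.** *In a dynamic stream of points with $k$ colors, the SFP cost can be $(1+\varepsilon)$-approximated in space $k^3(\log\Delta)^{c(\varepsilon)}$. The case $k=1$ is Steiner tree.*

*Remark.* The exponent $c(\varepsilon)$ grows as $\varepsilon\to0$, whereas [CJKV22] ask for space $\operatorname{poly}(\varepsilon^{-1}\log\Delta)$. Our query procedure runs in polylogarithmic space but takes time $2^{\operatorname{polylog}\Delta}$. Theorem 1.1 does not treat pairs whose two points arrive separately.

### 1.2 Related Work

Offline, SFP has a 2-approximation in general graphs [AKR95]. Approximation schemes in the plane [BKM15, BH12] extend the framework of Arora [Aro98], and they generalize to doubling metrics [CHJ18, GB21]. With query access to a general metric, the cost can be estimated within $O(\log k)$ in sublinear time [MRTV25, MT26].

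We borrow several ideas.

- Our grid steps follow Arora's dynamic program (DP), and sealing them periodically is the shifting technique [Bak94]. Cutting off regions of large cost appears in [BGK16].
- Alternating between safe splits and grid searches is the strategy of Saks and Seshadhri [SS17] for estimating the longest increasing subsequence.
- Lemma 5.3 is in the spirit of Jones's traveling salesman theorem [Jon90] and of corona decompositions [DS91]. Controlling cones through projections goes back to [MO18, CT20]. We prove the version we need from scratch.
- Lemma 3.1 adapts the face-counting argument of [ADDJS93], and Lemma 3.2 is a local variant of restricted Steiner trees [BD97]. Lemma 4.5 is the usual second-moment bound for percolation on trees [Lyo92].

## 2 Technical Overview: A Dynamic Program That Can Be Sampled

A long demand can run through the networks built for short demands and pay only for the gaps between them. This discount may come from any of the $\log\Delta$ scales, and the best route depends on where it is available.

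A sum can be estimated from a few random terms, but a minimum needs good estimates of all its arguments. Each level of nested minimization therefore costs a polylogarithmic factor in space. We design a DP with only a constant number of such levels.

**Separating sparse regions.** If the short demands in a square can be covered by cells whose total side length is small compared with the square, they offer little discount. We solve them separately. In each remaining subproblem, the surroundings of every terminal are dense at all scales.

**Series steps.** Suppose all terminals of a subproblem lie in a thin double cone with apex $z$. Then we lose almost nothing by routing everything that crosses from one half to the other through $z$. The subproblem splits in two with no decision to make, so its value is a sum. If few such apexes exist, we take an Arora-style *grid step*, which is a minimization.

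**Sealing.** At every $D$-th grid step along a branch of the recursion, we pay for the routes inherited from above directly, with no discount. This removes the dependence between what is above and what is below. Minimizations are then nested only $D$ deep.

**Why sealing is cheap.** Sealing loses only where the optimal network has a long route. We show that the grid steps along such routes have total size $O(\mathrm{OPT})$, rather than $O(\mathrm{OPT}\log\Delta)$. A grid step there has one of three causes: a new route begins, dense short demands lie beside the route, or the network bends. We charge the first two causes to disjoint parts of the network, and the third to random lines that cross it twice. Sealing a $1/D$ fraction of these steps costs $O(\mathrm{OPT}/D)$.

**Streaming.** The sketch must be fixed before the DP is known. We use random percolation on the quadtree, restarted about $D$ times, and store the data near every cell it reaches.

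### 2.1 Could Other Approaches Work?

Keeping one MST sketch per color, as in [CJKV22], takes space at least $k$. Tree embeddings lose a logarithmic factor, because they charge a short demand again at each larger scale. Sampling Arora's DP directly meets a minimization at every level, so the number of samples is multiplied at every level.

## 3 Preliminaries

A *network* is a finite union of segments, and $\operatorname{len}$ denotes length. For a set $\sigma$ of point pairs, $\mathrm{SF}(\sigma)$ is the least length of a network that connects every pair. We write $\mathrm{SF}(\sigma\mid\sigma')$ for the least length when the pairs of $\sigma'$ are free edges. A demand $d$ has distinct integer *terminals* $s_d,t_d$, at distance $|d|$.

A *cell* of level $j$ is a square of side $2^j$ in the dyadic grid; negative levels are allowed. For a square $S$, the concentric square $t$ times as wide is $tS$.

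**Parameters.** Fix $\varepsilon\le1/10$, and put $K=\lceil1/\varepsilon\rceil+2$ and $\beta=\eta=\varepsilon/100$. The integer $D=D(\varepsilon)$ is chosen at the end of Section 5. The notation $O(\cdot)$ hides factors that depend on $\varepsilon$ but not on $D$. The exponent in "polylog" may depend on both.

We assume that $\Delta$ is large in terms of $\varepsilon$, since otherwise we can store the input. Let $L=\Theta(\log\Delta)$ be a power of two such that all levels we use lie in $[-L,L]$. Put
$$M=L^{20},\qquad R=M^5,\qquad B=M^6 .$$
We describe random lines by real numbers and ignore ties. A precision of $O(L)$ bits suffices, because our probability bounds concern only distances of at least $2^{-L}$.

**Sketching tools.** We use two standard linear sketches for vectors with dimension and entries $2^{O(L)}$. One recovers a vector with at most $n$ nonzero entries in space $n\operatorname{poly}(L)$. The other estimates the number of nonzero entries within factor 2 in space $\operatorname{poly}(L)$. Both succeed with high probability; see [KNW10] and [CJKV22, Appendix A].

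**Structured solutions.** The next two lemmas are proved in Appendix A.

**Lemma 3.1 (Local solutions).** *Every instance $I$ has a solution $G$ of length at most $(1+\varepsilon)\mathrm{SF}(I)$ in which each demand $d$ is connected by a path $\pi(d)$ that stays within distance $K|d|$ of $s_d$.*

A *hyperedge* on a point set $X$ is a connected network $h$ together with a set $X(h)\subseteq X\cap h$ of at least two *vertices*. A *chain* is a sequence of hyperedges in which consecutive ones share a vertex.

**Lemma 3.2 (Hyperedges).** *For every network $G$ and finite set $X$ of integer points, there are hyperedges on $X$ of total length at most $(1+\varepsilon)\operatorname{len}(G)$ with the following properties.*

1. *Each satisfies $|X(h)|\operatorname{diam}(h)=O(\operatorname{len}(h))$.*
2. *If a path of $G$ joins two points of $X$, then so does a chain. Each hyperedge $h$ of the chain meets the path at a point $z$ with $\operatorname{dist}(z,X)=\Theta(\operatorname{diam}h)$.*

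## 4 Streaming Dynamic Programming: Space Independent of $k$

We first reduce the input to instances of bounded local weight. We then define the DP offline, and show how to evaluate it from a sketch.

### 4.1 Reducing to Light Instances

**Rounding.** Let $\mu=L^2$. For $i\ge-\log\mu$, let $X_i$ be the set of terminals of demands of length at least $\mu2^i$. We define two kinds of *counters* of level $i$.

- For each cell of side $2^i/\mu$, a *point counter* counts the terminals in that cell of demands of length at least $\mu 2^i$.
- For each pair of level-$i$ cells, a *pair counter* counts the demands of length in $[\mu2^i,2\mu2^i)$ whose terminals lie in these cells.

A counter is *located* at the lower-left corner of its (first) cell, and its *weight* is $2^i$.

If a level-$i$ cell $C$ meets $X_i$, let $\operatorname{rep}(C)$ be the location of the first nonzero point counter of level $i$ in $C$. This is an integer point. The *rounded instance* $\mathcal D$ has the following demands of *class* $i$, where $C,C'$ are level-$i$ cells and pairs of equal points are omitted:

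- $(\operatorname{rep}(C),\operatorname{rep}(C'))$, if the pair counter of $C,C'$ is nonzero;
- $(\operatorname{rep}(C),\operatorname{rep}(\text{parent of }C))$, if $C$ meets $X_{i+1}$.

A demand of class $i$ has length between $2^i/\mu$ and $4\mu2^i$. It is determined by the counters of levels $i$ and $i+1$ within distance $O(\mu2^i)$. Let $W=\sum_{d\in\mathcal D}|d|$, and let $Z_0$ be the total weight of the nonzero counters.

**Lemma 4.1.**

1. $\mathrm{OPT}\le\mathrm{SF}(\mathcal D)\le(1+O(1/L))\,\mathrm{OPT}$.
2. $Z_0=O(L^5)\,\mathrm{OPT}$, $\;W=O(L^7)\,\mathrm{OPT}$, *and* $W=O(L^6)Z_0$.
3. *For $\rho\le\rho'$, any square of side $\rho'$ contains terminals of only $O(L^9(\rho'/\rho)^2)$ rounded demands of length at least $\rho$.*

*Proof.* At the lowest level, every terminal is its own representative. Demands of the second kind link a point of $X_i$ to the representative of its level-$i$ cell. Hence a solution of $\mathcal D$ solves the input.

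Conversely, let $F$ be an optimal solution of the input. It has length at least $2^i$ within distance $2^i$ of each point of $X_i$. So $n_i=O(\mathrm{OPT}/2^i)$ level-$i$ cells meet $X_i$. Joining each representative to a point of $X_i$ costs $O(n_i2^i/\mu)$.

At most $\mathrm{OPT}/(\mu2^i)$ components of $F$ meet $X_i$. Merging those that have points of $X_i$ in a common level-$i$ cell costs $O(\mathrm{OPT}/\mu)$. Doing both at all levels solves $\mathcal D$, which proves item 1.

Items 2 and 3 follow because each level-$i$ cell that meets $X_i$ accounts for $O(\mu^2)$ counters and $O(\mu^2)$ demands of class $i$. ∎

**Cutting off heavy cells.** From now on, cells belong to a randomly shifted dyadic grid, with one top cell that contains the whole domain. The rounded instance does not depend on this shift.

For each level $j$, each point counter of level $i$ tosses a coin with success probability $\min\{1,2^{i-j}/M^3\}$. The coins are $\Theta(L)$-wise independent. The *fire counter* of a level-$j$ cell $Q$ is the sum of the point counters located in $Q$ whose coin for $j$ succeeds. It has level $j$ and is located at a corner of $Q$. We call $Q$ *fired* if this counter is nonzero or if $Q$ is the top cell.

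Drop each $d\in\mathcal D$ whose terminals lie in different cells of some side at least $M|d|$. Assign every other demand to the instance $I_Q$ of the smallest fired cell $Q$ that contains both its terminals.

**Lemma 4.2.** *The dropped demands have expected total length $o(\mathrm{OPT})$, and $\mathbb E\sum_Q\mathrm{SF}(I_Q)\le\mathrm{SF}(\mathcal D)+o(\mathrm{OPT})$. With high probability every $I_Q$ is **light**: for each cell $C$, its demands with $s_d\in C$ and $|d|\le8\operatorname{side}(C)$ have total length at most $\operatorname{polylog}\cdot\operatorname{side}(C)$.*

*Proof.* A demand is dropped with probability $O(1/M)$. The fired cells other than the top cell have expected total side
$$O(LZ_0/M^3)=O(L^6/M^3)\,\mathrm{OPT}.\tag{1}$$
A surviving demand with exactly one terminal in a cell $Q'$ has length at least $\operatorname{side}(Q')/M$. By Lemma 4.1, there are $O(L^9M^2)$ such demands.

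Take an optimal solution of $\mathcal D$. Give $I_Q$ the part that lies in $Q$ and outside the maximal fired proper subcells $Q'$ of $Q$. Add the boundaries of these $Q'$, and that of $Q$ unless it is the top cell. Join each terminal of $I_Q$ in $Q'$ to $\partial Q'$. This solves $I_Q$. The extra length is $O(L^9M^2)$ times (1), which is $o(\mathrm{OPT})$.

For lightness it suffices to consider proper subcells $C$ of $Q$. If $C$ is fired, the count above applies. With high probability, in every cell that is not fired the coins of the nonzero point counters have total success probability $O(L)$; this is the Chernoff bound for limited independence [SSS95]. A demand of class $i$ with $|d|\le8\operatorname{side}(C)$ has $2^i\le8\mu\operatorname{side}(C)$, and $s_d$ is the location of a nonzero point counter of level $i$. The total length is therefore $O(\mu^3M^3L)\operatorname{side}(C)$. ∎

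### 4.2 Offline Algorithm

Fix one instance $I=I_Q$, and let $W_I$ be the total length of its demands. We call a quantity *negligible* if its expectation is $O(L^3W_I/M)$. Summed over all instances, this is $o(\mathrm{OPT})$.

**Dense and sparse cells.** Let $\operatorname{lev}(d)$ be the least $i$ with $2^i\ge K|d|$. The *hot cells* of $d$ are the 25 cells of level $i=\operatorname{lev}(d)$ in $5C$, where $C$ is the level-$i$ cell containing $s_d$. They cover the disk of radius $2\cdot2^i$ around $s_d$, and they lie within distance $5\cdot2^i$ of $s_d$.

For a level-$j$ cell $S$, consider the hot cells of level below $j$ inside $15S$. Let $\mathcal U(S)$ be the maximal ones, and let $u(S)$ be the sum of their sides.

**Definition 4.3.** A labeling of the cells of level at most that of $Q$ as *dense* or *sparse* is *valid* if the following holds for every cell $S$, of level $j$.

- If a demand of level at least $j$ has a terminal in $15S$, then $S$ is dense.
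- Otherwise, $S$ is dense if $u(S)>2\eta2^j$, and sparse if $u(S)<\eta2^j$.

**Pieces.** Fix a valid labeling. For a sparse level-$j$ cell $S$, call $t\in[2,3]$ *good* if the boundary of $tS$ avoids $3U$ for every $U\in\mathcal U(S)$ of side at least $2^j/M$. The other values of $t$ have measure at most $12\eta\le1/2$. Choose a good $t$ uniformly, using one random number per level. We call $S^*=tS$ a *separator* of level $j$.

Drop every demand $d$ with $2^{\operatorname{lev}(d)}<2^j/M$ such that $s_d$ is within distance $10\cdot2^j/M$ of $\partial S^*$. The choice of $t$ and this rule give:

> **(∗)** If $d$ survives and $\operatorname{lev}(d)<j$, then its hot cells are all inside $S^*$ or all outside it. If $U\in\mathcal U(S)$ contains one of them, then $3U$ avoids $\partial S^*$.

Order the separators by increasing level, breaking ties in a fixed way, and put $Q$ itself last. The *piece* $P$ of a separator consists of the surviving demands for which it is the first separator containing $s_d$. By (∗) and Definition 4.3, the set $X_P$ of its terminals lies inside that separator and outside all earlier ones.

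**The recursion tree.** Each piece has a tree of *nodes*. A node has a convex polygon, a *size* $r$ and a center. Its *box* is the square of side $6r$ around its center. The root has the separator as its polygon, with the same center and with size equal to its side.

The *resolution* of a node is the largest power of two that is at most $r/M^2$. Its *content cells* are the cells of that side that meet its polygon and lie in no earlier separator of at least their level. Their centers are its *content points*. We use three immediate facts:

- Every terminal of $P$ in the polygon lies in a content cell.
- Every content cell of a child lies in a content cell of its parent.
- A content cell is dense, and so are its ancestors of side less than a third of the root's size.

A node is a *leaf* if it has no content or if $r<1/10$. Otherwise it takes one of two steps. The root always takes a grid step.

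*Grid step.* The *cut scale* is $\lambda=r/B$. The *cut lines* form a randomly shifted grid of side $\lambda$. Each grid square that meets the polygon gives a child, called a *top*. Its polygon is the intersection, its size is $2\lambda$, and its center is that of the square.

A top fixes coordinates $(x,y)$ whose $x$-axis is parallel to a farthest pair of its content points. Its *slab* is the $x$-interval of length $2\lambda$ around its center.

*Series step.* Consider a node other than the root. A position $x_0$ in the middle half of its slab is *admissible* if for some $y_0$, every content point $(x,y)$ satisfies
$$|y-y_0|\le\beta|x-x_0|+r/M.\tag{2}$$
If the admissible positions have measure less than $r/4$, the node takes a grid step.

Otherwise choose an admissible $x_0$ uniformly, take the least such $y_0$, and call $z=(x_0,y_0)$ the *cut point*. The cut scale is $\lambda=r$. The cut line $x=x_0$ splits the polygon and the slab between two children. Each child keeps the coordinates, has center $z$, and has size equal to the length of its slab.

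All nodes of the same depth share their random numbers, and different depths are independent. Sizes shrink by a factor of at least $4/3$ per step, so the depth is $O(L)$. The content of a node lies in its box.

The *series tree* of a top consists of the top and all nodes reached from it by series steps. Each of its branches ends at a leaf or a grid node.

**Issuing demands.** The root *owns* the whole piece. A node $N$ with cut scale $\lambda$ *issues* the set $\operatorname{Iss}(N)$ of its owned demands of length at least $\lambda/M$. Any other owned demand $d$ is dropped if a cut line passes within distance $K'|d|$ of $s_d$. Otherwise it becomes owned by the child that contains it. The constant $K'\ge1$ is fixed in Section 5.3. Leaves own no demands.

**The dynamic program.** A *state* $\sigma$ of a node is a set of point pairs in its box, called *requests*. A *top state* consists of at most $M^4$ pairs of integer points in the top's grid square.

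The *generation* of a grid node is the number of grid nodes above it. Choose $\tau$ uniformly modulo $D$, and call a grid node *sealed* if its generation is $\tau$ modulo $D$. We define $T(N,\sigma)$ as follows.

- At a leaf, $T(N,\sigma)=\mathrm{SF}(\sigma)$.
- At an unsealed grid node, the minimum below ranges over top states $\sigma_c$ of the children $c$:
$$T(N,\sigma)=\min_{(\sigma_c)}\Big[\mathrm{SF}\big(\sigma\cup\operatorname{Iss}(N)\ \big|\ \textstyle\bigcup_c\sigma_c\big)+\sum_cT(c,\sigma_c)\Big].\tag{3}$$
- At a sealed grid node, $T(N,\sigma)=\mathrm{SF}(\sigma)+T(N,\emptyset)$, where $T(N,\emptyset)$ is given by (3).
- At a series node, let $\phi$ move each point parallel to the $y$-axis to the nearest point of the *cone*
$$|y-y_0|\le16\beta|x-x_0|+2r/M .$$
Apply $\phi$ to the endpoints of all pairs in $\sigma\cup\operatorname{Iss}(N)$. Replace each pair $(p,q)$ that crosses the cut line by $(p,z)$ and $(z,q)$. This gives states $\sigma_1,\sigma_2$ for the children $N_1,N_2$. With $p$ ranging over the distinct endpoints,
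$$T(N,\sigma)=\sum_p|p-\phi(p)|+T(N_1,\sigma_1)+T(N_2,\sigma_2).\tag{4}$$

By Lemma 4.1, a series node issues $O(L^9M^2)$ demands. Hence every state that arises has at most $R$ requests. Let $\operatorname{val}(I)$ be the sum of $T(\text{root},\emptyset)$ over all pieces.

**Lemma 4.4.** *Fix any valid labeling. The total length $\ell$ of the demands dropped in this subsection is negligible, and $\operatorname{val}(I)+\ell\ge\mathrm{SF}(I)$ always. Moreover, $\mathbb E\operatorname{val}(I)\le(1+6\varepsilon)\mathrm{SF}(I)+O(L^3W_I/M)$.*

We prove this lemma in Section 5.

### 4.3 Evaluating the Dynamic Program in Streaming

A *sampler* gives each cell an unbiased bit. The bits are pairwise independent within a level and independent across levels. A cell $C$ is *reached* from its ancestor $C_0$ if all cells below $C_0$ on the path down to $C$ have bit 1. This has probability $\operatorname{side}(C)/\operatorname{side}(C_0)$.

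**Lemma 4.5.** *Activate some level-$j$ cells, called seeds, pairwise independently with probability $p$. Let $w$ be weights on their subcells such that $\sum_{C\subseteq C'}|w(C)|\le F\operatorname{side}(C')$ for every cell $C'$ of level at most $j$. Sum $w(C)2^j/(p\operatorname{side}(C))$ over the cells $C$ reached from active seeds. This is an unbiased estimate of $\sum_Cw(C)$, with variance $O(LF\|w\|_1 2^j/p)$.*

*Proof.* Cells under different seeds are reached independently. Suppose two cells under one seed have lowest common ancestor $C'$. The probability of reaching both is the product of their probabilities times $2^j/(p\operatorname{side}(C'))$. Now sum over the first cell, over its $O(L)$ ancestors $C'$, and over the second cell inside $C'$. ∎

**Lemma 4.6.** *Suppose all instances are light. A linear sketch of polylogarithmic size yields, with probability $9/10-o(1)$, an estimate of $\sum_Q\operatorname{val}(I_Q)$ with additive error $o(\mathrm{OPT})$. The labeling it uses is valid with high probability, and is independent of the random choices in Section 4.2.*

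*Proof.* We first describe the estimator as if all counters were available. We then show that it reads only counters that we can store.

By estimating the number of nonzero counters at each level, and by Lemma 4.1, we obtain a power of two $Z$ with $W\le Z\le\operatorname{polylog}\cdot\mathrm{OPT}$. We run the rest of the sketch for all $O(L)$ possible values in parallel, so we may assume that $Z$ is known.

**Step 1: the labeling.** To estimate $u(S)$, use the cells of $15S$ as seeds with $p=1$, and give each $U\in\mathcal U(S)$ weight $\operatorname{side}(U)$. Lightness gives $F=\operatorname{polylog}$. A median of means over one family of polylog samplers has error less than $\eta\operatorname{side}(S)/2$, with high probability for all $Q$ and $S$. Comparing the estimate with $1.5\eta\operatorname{side}(S)$ gives a valid labeling. This family is used for nothing else.

**Step 2: differences of DP values.** Write $\operatorname{diff}(N,\sigma)=T(N,\sigma)-T(N,\emptyset)$. By induction, $T$ is monotone in $\sigma$. At a leaf or a grid node, $0\le\operatorname{diff}(N,\sigma)\le\mathrm{SF}(\sigma)=O(R\operatorname{size}(N))$.

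Fix a node $N_0$ other than the root. Unroll (4) for both $\sigma$ and $\emptyset$ until leaves or grid nodes are reached. This expresses $\operatorname{diff}(N_0,\sigma)$ as a sum of terms $w_N$, one for each node visited, with $|w_N|=O(R\operatorname{size}(N))$.

Place $w_N$ on the cell that contains the center of $N$ and has side in $(\operatorname{size}(N)/2,\operatorname{size}(N)]$. Visited nodes of equal depth have disjoint slabs. So Lemma 4.5 applies with $O(1)$ seeds of side $\Theta(\operatorname{size}(N_0))$, with $p=1$, and with $F=O(RL)$.

The term $w_N$ is explicit at a series node, a leaf, or a sealed node. At an unsealed grid node it is a difference of two values of
$$\min_{(\sigma_c)}\Big[\mathrm{SF}\big(\sigma'\cup\operatorname{Iss}(N)\mid\textstyle\bigcup_c\sigma_c\big)+\sum_c\operatorname{diff}(c,\sigma_c)\Big].\tag{5}$$
We estimate each $\operatorname{diff}(c,\sigma_c)$ recursively, with an independent family of samplers for each depth of nesting. A sealed generation is reached after at most $D$ families.

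Suppose the inner estimates have error at most $\xi'\operatorname{size}(c)$ for all tops and all top states. Then they change the sum by $O(B\xi'\operatorname{size}(N_0))$. Given any $\xi=1/\operatorname{polylog}$, take $\xi'=\xi/B^2$. A median of means over polylog samplers then has error at most $\xi\operatorname{size}(N_0)$, except with probability $2^{-LR}$.

There are $2^{O(L)}$ nodes and $2^{O(LM^4)}$ top states, so a union bound completes the induction. Since $D$ is constant, every family has polylogarithmic size.

**Step 3: the total.** Let $g(N)=T(N,\emptyset)-\sum_cT(c,\emptyset)$, where $c$ ranges over the children of $N$. Then $\operatorname{val}(I)=\sum_Ng(N)$. By monotonicity, $g(N)=0$ unless $N$ issues a demand.

If $N$ issues a demand, then $|g(N)|\le\operatorname{polylog}\cdot\operatorname{size}(N)$. By (4) or (5), Step 2 estimates $g(N)$ within $\xi\operatorname{size}(N)$ for any desired $\xi=1/\operatorname{polylog}$. Let $d$ be the first demand issued by $N$, so that $\operatorname{size}(N)\le BM|d|$. Place the estimate on the cell that contains $s_d$ and has side in $(|d|/4,|d|/2]$. For small $\xi$, the errors add up to $o(\mathrm{OPT})$.

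Treat the instances $I_Q$ separately for each level $j$ of $Q$. Use all cells of side $\min\{2^j,Z\}$ as seeds, with $p=\min\{2^j,Z\}/Z$. Each seed lies in at most one such $Q$, so lightness gives $F=\operatorname{polylog}$. The variance is at most $\operatorname{polylog}\cdot WZ\le\operatorname{polylog}\cdot\mathrm{OPT}^2$. Averaging polylog repetitions gives error at most $\mathrm{OPT}/L^2$ at every level, with probability $1-o(1)$.

**Step 4: what is stored.** Call two cells *near* if both sides and their distance are at most a sufficiently large polylogarithmic multiple of the smaller side. Treat a counter as a cell of its level at its location.

Let $\mathcal K_0$ contain the cells reached in Step 3 and all cells of side at least $Z$. Let $\mathcal K_{t+1}$ contain every cell near a cell of $\mathcal K_t$, and every cell reached from such a cell by a sampler of family $t+1$. Families $1,\dots,D$ are those of Step 2, and family $D+1$ is that of Step 1. We apply sparse recovery to the counters near cells of $\mathcal K_{D+1}$.

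These sets do not depend on the input, and membership can be tested in polylogarithmic time. Induction on $t$ gives
$$\Pr[C\in\mathcal K_t]\le\operatorname{polylog}\cdot\operatorname{side}(C)/Z,$$
because $C$ has $O(L)$ ancestors and each is near polylog cells. By Lemma 4.1 and (1), the expected number of nonzero stored counters is polylogarithmic. So recovery succeeds with probability $9/10-o(1)$.

It remains to check that these counters suffice. Suppose that, while working on $I_Q$, the estimator reaches a cell $C$ at nesting depth $t$. Call $C$ and its ancestors up to the level of $Q$ the *lineage* of $C$. The lineage lies in $\mathcal K_t$, by induction: its cells below the seed are reached, and the others are near the lineage of the calling cell.

The counters near the lineage determine the rounded demands near it and the fired cells that contain them. Hence they determine which of these demands belong to $I_Q$, and also the hot cells near the lineage. The weight placed on $C$ depends on only three more things:

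- the labels of cells near the lineage, which determine the separators;
- the content and cuts of the node concerned and of its ancestors, which those separators determine from the root down;
- recursive estimates, whose seeds are near $C$.

Each label is computed by family $D+1$ from seeds near the lineage. So every counter that is read is stored.

Finally, all enumerations run in polylogarithmic space. This includes the Steiner forest values in (5). They involve polylog points, and we approximate them within $2^{-L}$ by trying all topologies with Steiner points on a fine grid. ∎

### 4.4 Proof of Theorem 1.1

Maintain the sketch of Lemma 4.6. Each update changes $O(L^2)$ counters, which gives the space and update time.

Let $V=\sum_Q\operatorname{val}(I_Q)$, and let $\ell$ be the total length of all dropped demands. By Lemmas 4.1, 4.2 and 4.4, the quantity $V+\ell-\mathrm{SF}(\mathcal D)$ is nonnegative and has expectation at most $(6\varepsilon+o(1))\mathrm{OPT}$. Also $\mathbb E\ell=o(\mathrm{OPT})$.

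Markov's inequality gives $|V-\mathrm{OPT}|\le61\varepsilon\,\mathrm{OPT}$ with probability $9/10-o(1)$. Apply Lemma 4.6 and rescale $\varepsilon$. ∎

*Proof of Corollary 1.2.* For each color and each level $j\ge0$, consider the lattices $a+2^j\mathbb Z^2$, where $a$ ranges over an integer grid of spacing about $\max\{1,\varepsilon2^j/k\}$. There are $O(k^2)$ of them. For each one, sketch the demands that join the points of the color to their nearest lattice points. All sketches use the same randomness.

Independently, obtain one point of each color and its diameter up to a constant factor, by $\ell_0$-sampling and [CJKV22, Section 4.3]. For each color of positive diameter, choose $2^j$ between $4$ times its diameter and a constant times its diameter. Choose $a$ so that a lattice point lies within $\varepsilon\,\mathrm{OPT}/k$, up to an absolute constant, of the sampled point. All points of the color are then joined to this one lattice point.

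The sum of the chosen sketches is the sketch of an instance whose optimum is within an absolute constant times $\varepsilon\,\mathrm{OPT}$ of the original one. ∎

## 5 Proof of Lemma 4.4: Accuracy of the Dynamic Program

A demand is dropped with probability $O(1/M)$ at each level of separators and at each step of the recursion. Hence $\ell$ is negligible.

By induction, $T(N,\sigma)$ is at least the length of a network that connects $\sigma$ and all demands issued at or below $N$. Every demand is issued or dropped, so $\operatorname{val}(I)+\ell\ge\mathrm{SF}(I)$.

For the upper bound, fix $G$ and the paths $\pi(d)$ from Lemma 3.1. They do not depend on the random choices of Section 4.2.

### 5.1 Separating the Pieces

**Lemma 5.1.** *There are networks $G_P$, one for each piece, of total length at most $(1+\varepsilon)\operatorname{len}(G)$. Each $d\in P$ has a path in $G_P$, every point $z$ of which is within distance $2\min\{\operatorname{dist}(z,X_P),2^{\operatorname{lev}(d)}\}$ of $\pi(d)$.*

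*Proof.* In this proof cells are closed. Fix $P$, and call a cell $U$ *foreign* if $3U$ contains no point of $X_P$. Start with the paths $\pi(d)$ for $d\in P$, and call their points *original*.

Process the sparse cells $S$ in order of decreasing level $j$. *Activate* $S$ if the current path of some $d\in P$ of level at least $j$ has an original point in a foreign $U\in\mathcal U(S)$ with $U\subseteq3S$.

On activation, add a new copy of the boundary of every foreign $U\in\mathcal U(S)$. Reroute along it each path of level at least $j$ that has an original point in $U$, from its first visit to $U$ until its last. This costs at most $8\eta2^j$. Let $G_P$ be the union of the final paths. The distance bound holds because each such $U$ is foreign, meets $\pi(d)$, and has level below $\operatorname{lev}(d)$.

The path that activates $S$ has its terminals outside $15S$, so it crosses $5S\setminus3S$. Let $A(S)$ be its part in $5S$ that lies outside $11U$ for every hot cell $U$ of level below $j$. Then $\operatorname{len}A(S)\ge(1-22\eta)2^j\ge2^j/2$.

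*The sets $A(S)$ of one piece are disjoint.* Suppose $z\in A(S)\cap A(S')$, where $S'$ has level $j'\le j$ and is processed later. Then $3S'\subseteq15S$. No hot cell $U$ with level in $[j',j)$ meets $3S'$, since otherwise $z\in11U$. So the demand that activates $S'$ has level at least $j$, and the foreign cell involved belongs to $\mathcal U(S)$. That path was already rerouted when $S$ was processed, a contradiction.

*Each original point serves only one piece.* Let $z\in\pi(d_1)\cap\pi(d_2)$, with $d_i\in P_i$. Suppose that the separator $S^*$ of $P_2$ is earlier than that of $P_1$, and let $j$ be its level.

Then $\operatorname{lev}(d_2)<j$. By (∗), $z$ lies in some $U\in\mathcal U(S)$ with $3U\subseteq S^*$, so $U$ is foreign to $P_1$. Also by (∗), $\operatorname{lev}(d_1)\ge j$. Hence, once $S$ is processed for $P_1$, the point $z$ is no longer an original point of any of its paths. Until then $z$ lies in no set $A(S')$, because it is in a hot cell of lower level.

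Let $a_P$ be the length of the original points in the sets $A(S)$ of $P$, and let $b_P$ be the length added for $P$. We have shown that $b_P\le16\eta(a_P+b_P)$ and $\sum_Pa_P\le\operatorname{len}(G)$. The original points that remain in the networks $G_P$ also have total length at most $\operatorname{len}(G)$. The total is at most $(1+32\eta)\operatorname{len}(G)$. ∎

### 5.2 Counting Series Trees

Fix a constant $c\ge1$. Call a series tree *relevant* to a point $m$ and a scale $\rho$ if:

- its top has size at least $\rho/c$; and
- it contains a node of size at most $cM^2\rho$ that has a content point within distance $c\rho$ of $m$.

**Lemma 5.2.** *For fixed $m$ and $\rho$, the expected number of relevant series trees, over all pieces, is $O(1)$. The non-root nodes with content have expected total size $O(L^2W_I)$.*

*Proof.* The disk of radius $3c\rho$ around $m$ contains the content cell in question.

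We first count the pieces that can have a relevant tree. Their separators meet the disk and have side at least $\rho/c$. Only $O(1)$ of them have level below $\log(c\rho)$. Of the others, an expected $\sum_jO(\rho/2^j)=O(1)$ have a boundary that meets the disk. The rest contain the disk, and the first of these excludes the content cell from all later pieces.

Now fix a piece. Explore its tree from the root, keeping the nodes whose polygons meet the disk. Expand only nodes of cut scale $\lambda\ge\rho/(2c)$. An expanded node keeps $1+O(\rho/\lambda)$ children in expectation. Each dyadic range contains $O(1)$ of the cut scales along a path, so the product of these factors is $O(1)$. Thus the explored tree has $O(1)$ leaves in expectation.

The top of a relevant tree is explored. Take the last explored node on the path from this top to the node that witnesses relevance. Its size is at most $cM^2\rho$. Every top below it has size at most $2cM^2\rho/B<\rho/c$. Hence the nodes taken for different relevant trees are incomparable, which proves the first claim.

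The dense cells of any one level have total side $O(W_I)$. Indeed, those near a terminal of at least their level are charged to its demand. The others satisfy $\operatorname{side}(S)\le u(S)/\eta$, and each hot cell is counted in $O(1)$ of them.

A top with content and with size in $[2^j,2^{j+1})$ has a content point in a dense level-$j$ cell. Applying the first claim to each dense cell shows that the tops have expected total size $O(LW_I)$. The nodes of a series tree at one depth have total size at most that of its top, which gives the second claim. ∎

### 5.3 Constructing a Solution

Apply Lemma 3.2 to each $G_P$ and $X_P$. The resulting hyperedges have total length at most $(1+\varepsilon)^3\mathrm{SF}(I)$. By Lemma 5.1, each $d\in P$ has a chain such that:

- each of its hyperedges $h$ is within distance $O(\operatorname{diam}h)$ of $\pi(d)$;
- the $\operatorname{diam}(h)$-neighborhood of each such $h$ is within distance $K'|d|$ of $s_d$, for a constant $K'$.

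This is the constant $K'$ of Section 4.2.

We now choose states from the root down, ignoring sealing. A node $N$ receives a state $\sigma_N$, a family of *intact* hyperedges, and a *bent network* $Y_N$. The root receives the empty state and all hyperedges of the piece. The bent network is empty at the root and at every top. Grid steps create further hyperedges, called *connectors*.

A hyperedge is *active* at $N$ if it is a connector, or if it lies on the chain of a demand issued above $N$. We maintain this invariant:

> Every request of $\sigma_N$ is connected by $Y_N$ together with the active intact hyperedges. Its endpoints are terminals in the polygon of $N$, or points of $Y_N$ that come from the cut points at the ends of the slab. Intact hyperedges attach only at vertices of hyperedges, including those absorbed into $Y_N$.

A step *hits* an intact hyperedge $h$ if a cut line passes within distance $\operatorname{diam}(h)$ of it. A hyperedge that is not hit passes to the child containing it, and its diameter is at most that child's size. So no intact hyperedge reaches a leaf, and $T(N,\sigma_N)\le\operatorname{len}(Y_N)$ at leaves. By the rule for dropping demands, the chain of a demand stays intact as long as the demand is owned.

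**Series steps.** Absorb the hit hyperedges into $Y_N$, and apply $\phi$ to $Y_N$. Add the segment of length $4r/M$ in which the cut line meets the cone. Split the result along the cut line, giving this segment to both children.

By (2), $\phi$ fixes every terminal in the polygon. Every connection that crosses the cut line now does so on the added segment, which contains $z$. So the invariant holds for the states prescribed by (4).

To bound the length, use the norm
$$\|(x,y)\|=\max\Big\{\sqrt{x^2+y^2},\ |x|\sqrt{1+(16\beta)^2}\Big\}.$$
It is at least the Euclidean norm, and at most $1+\varepsilon$ times it. The map $\phi$ does not increase length in this norm. Indeed, it preserves $x$, and every part that it moves lands on a line of slope $\pm16\beta$.

The norm is the same throughout a series tree. So the bent networks at the ends of its branches have total length at most $1+\varepsilon$ times that of the absorbed hyperedges, plus the added segments.

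The sum in (4) involves only the cut points at the ends of the slab. Let $z'$ be one of them, created at a node of size $r'$, and suppose it has not yet moved. Compare $z'$ and $z$ with a content point of the current node, using (2) for both steps. Their heights differ by at most $2\beta r+5r'/M$, while their positions differ by at least $r/4$.

So $z'$ does not move while $r\ge3r'/(\beta M)$. Afterwards it moves by $O(r)$ per step, which is $O(r'/M)$ in total. By Lemma 5.2, these movements and the added segments are negligible.

**Grid steps.** The *ports* of $N$ are the following terminals in its polygon:

- the vertices of hit hyperedges;
- the vertices of hyperedges absorbed into $Y_N$;
- the terminals that are endpoints of pairs in $\sigma_N\cup\operatorname{Iss}(N)$.

Divide each grid square into $M^4$ squares of side $\lambda/M^2$. In each small square that contains ports, choose one as its *hub*. Join every other port to its hub twice: once by a segment paid for at $N$, and once by a connector given to the child.

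Call two hubs of a child $c$ equivalent if its active intact hyperedges join them. Let $\sigma_c$ be a spanning forest of this relation. It is a top state, and the invariant holds.

At $N$ we pay for $Y_N$, the hit hyperedges, and the segments to the hubs. Together with the states $\sigma_c$, these connect $\sigma_N\cup\operatorname{Iss}(N)$. Indeed, each maximal run of hyperedges that were not hit stays in one child, and begins and ends at ports.

Each port costs $O(\lambda/M^2)$. We bound the total in three parts.

- Ports from $\sigma_N$ cost $O(R\operatorname{size}(N)/B)=O(\operatorname{size}(N)/M)$.
- Ports from an issued demand $d$ cost $O(|d|/M)$.
- If $h$ is hit at cut scale $\lambda'$, its vertices cost $O(|X(h)|\lambda'/M^2)$. A step of cut scale $\lambda'$ hits $h$ with probability $O(\operatorname{diam}(h)/\lambda')$, and there are $O(L)$ steps. By Lemma 3.2, the expected cost is $O(L\operatorname{len}(h)/M^2)$.

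The last bound also applies to connectors, where it gives a geometric series. So the expected total cost of ports, including the length of all connectors, is $O(L^2W_I/M)$.

Every hyperedge is hit exactly once. Hence the solution costs at most $(1+\varepsilon)^4\mathrm{SF}(I)\le(1+5\varepsilon)\mathrm{SF}(I)$, plus a negligible amount.

### 5.4 Error Analysis for Sealing

At a sealed node we can keep the same states for the children and pay $\mathrm{SF}(\sigma_N)$ in addition. Our construction does not depend on $\tau$. So sealing adds, in expectation over $\tau$,
$$\frac1D\sum_{N\text{ a grid node}}\mathrm{SF}(\sigma_N).\tag{6}$$
We show that this sum is $O(\mathrm{SF}(I))$ in expectation, plus a negligible amount.

Call a non-root grid node $N'$ *threatened* if one of its intact hyperedges lies on the chain of a demand of length at least $M\operatorname{size}(N')$.

**Reduction to threatened nodes.** The requests of $\sigma_N$ are connected by $Y_N$ and the active intact hyperedges. Keep $Y_N$ and the connectors. Keep also the hyperedges that are hit at $N$ or in the series trees of its children. Summed over $N$, these cost $O(\mathrm{SF}(I))$ plus a negligible amount, because a connector is counted $O(L)$ times.

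Every other active hyperedge arrives intact at a grid node $N'$ of the next generation. It lies on the chain of a demand issued above $N$. That demand has length at least $\operatorname{size}(N)/(2M)$, while $\operatorname{size}(N')\le2\operatorname{size}(N)/B$. So $N'$ is threatened, and its box contains the vertices of the hyperedge.

Replace these hyperedges by the boundaries of the maximal such boxes. The boundaries of two overlapping maximal boxes intersect. If an endpoint of $\sigma_N$ lies in one of these boxes, join it to the boundary. The result connects $\sigma_N$. The last segments cost $O(R\operatorname{size}(N)/B)$, which is negligible in total. It remains to bound the total size of the threatened nodes.

**Threatened nodes.** A point is *dense between* $r_0$ and $r_1$ if all cells that contain it and have side in $[r_0,r_1]$ are dense. The following lemma is proved in Section 6.

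**Lemma 5.3 (Cones).** *There is a constant $\Lambda$ and a finite set of **marks** $(m,\rho)$, which depend only on $G$, its paths and the labeling, with $\sum\rho=O(\operatorname{len}G)$ and the following property.*

*Let $r_0\le r'\le r_1$ be powers of two. Let $p$ be dense between $r_0$ and $r_1$, and within distance $r'$ of a path $\pi(d)$ with $2^{\operatorname{lev}(d)}\ge r'$. Suppose that no mark with $r_0/\Lambda\le\rho\le\Lambda r_1$ has $|m-p|\le\Lambda\rho$.*

*Then there is a direction $w$ with this property: whenever $\Lambda r_0\le|p-p'|\le r_1$ and $p'$ is dense between $|p-p'|/\Lambda$ and $r_1$, the line $pp'$ makes an angle of at most $\beta/20$ with $w$.*

Fix a series tree whose top has size $r^*$. Let $\omega$ be the larger of $r^*/M$ and the diameter of the top's content points. Any two content points of nodes in the tree are within distance $2\omega$.

Let $N$ be a threatened node of the tree, of size $r$. The inadmissible positions in the middle half of its slab have measure at least $r/4$. The slabs of different threatened nodes of the tree are disjoint. So it suffices to bound the measure of these positions.

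Let $x_0$ be such a position. Let $p$ be the content point of $N$ whose $x$-coordinate is closest to $x_0$, and let $g$ be that distance. Then $g<2\omega/\beta$, since otherwise the height of $p$ satisfies (2).

If $\omega=r^*/M$, all such positions in the tree lie in an interval of length $O(r^*/M)$. By Lemma 5.2, these trees contribute a negligible amount. So assume that $\omega$ is the diameter.

Let $r_0$ be the least power of two that is at least $\beta^2g/(100\Lambda)$ and at least the resolution of $N$. Then
$$\Lambda r_0\le\beta\omega/20\qquad\text{and}\qquad\Lambda r_0\le\beta g+r/M .$$
Since $N$ is threatened, $p$ is within $O(r)$ of the path of a demand of length at least $Mr$. So we may take $r'=\Theta(r)$ and $r_1=\Theta(r^*)$ in Lemma 5.3, with $r_1\ge2\omega$. Content points are dense from their resolution up to $r_1$.

Suppose that no mark is present, and let $w$ be the direction given by the lemma. Each point of the top's farthest pair is within distance $\beta\omega/10$ of the line through $p$ in direction $w$. This follows from the lemma if the point is at distance at least $\beta\omega/20$ from $p$, and is trivial otherwise. Hence the $x$-axis makes an angle of at most $\beta/4$ with $w$.

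Now let $p'=(x,y)$ be a content point of $N$.

- If $|p-p'|\ge\Lambda r_0$, then $pp'$ has slope at most $\beta/2$ in absolute value. Its extent in $x$ is at most $|x-x_0|+g\le2|x-x_0|$.
- Otherwise $|p-p'|\le\beta g+r/M\le\beta|x-x_0|+r/M$.

In both cases (2) holds with $y_0$ equal to the height of $p$. So $x_0$ is admissible, a contradiction.

Therefore some mark $(m,\rho)$ with $r_0/\Lambda\le\rho\le\Lambda r_1$ is within distance $\Lambda\rho$ of $p$. Then $g=O(\rho)$, so $x_0$ is within $O(\rho)$ of the $x$-coordinate of $m$. Moreover, $r^*=\Omega(\rho)$ and $r=O(M^2\rho)$, so the tree is relevant to $(m,\rho)$.

The threatened nodes of the tree thus have total size $O(\sum\rho)$, summed over the marks to which it is relevant. The marks are fixed before the separators and cuts are chosen. By Lemma 5.2, the expected total over all trees is $O(\operatorname{len}G)$, plus the negligible amount above.

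So the expectation of (6) is $O(\mathrm{SF}(I))/D$ plus a negligible amount, with a constant that does not depend on $D$. Choose $D$ so that the first term is at most $\varepsilon\,\mathrm{SF}(I)$. This proves Lemma 4.4. ∎

## 6 Proof of Lemma 5.3: Cones Along the Optimal Network

Let $\delta=\beta/800$, and let $\Lambda$ be a sufficiently large power of two in terms of $\delta$ and $K$. We construct three kinds of marks and then verify the cone property. The *level* of the path $\pi(d)$ is $\operatorname{lev}(d)$.

### 6.1 Arcs

Go through the levels $j$ in decreasing order. While some point $q$ on a path of level at least $j$ is at distance more than $10\cdot2^j$ from all arcs chosen so far, choose a new *arc* of level $j$. It follows that path from $q$ until it first reaches distance $2^j/(4K)$ from $q$. This is possible because the demand has length more than $2^j/(2K)$. Add the mark $(q,2^j)$.

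The arcs are disjoint subsets of $G$, so these marks have total scale at most $4K\operatorname{len}(G)$. Let $\Gamma_j$ be the union of the arcs of level at least $j$. By construction:

> **(∗∗)** Every point on a path of level at least $j$ is within distance $10\cdot2^j$ of $\Gamma_j$.

### 6.2 Stray Cells

A dense level-$j$ cell $S$ is *stray* if
$$\operatorname{dist}(S,\Gamma_j)>50\cdot2^j\qquad\text{and}\qquad\operatorname{dist}(S,\Gamma_{j+8})\le200\cdot2^j .$$
Add a mark of scale $2^j$ at its center.

**Claim 6.1.** *The stray cells have total side $O(\operatorname{len}G)$.*

*Proof.* A stray cell has $\operatorname{dist}(15S,\Gamma_j)>40\cdot2^j$. By (∗∗), $15S$ contains no terminal of a demand of level at least $j$. So $u(S)\ge\eta2^j$, and it suffices to bound the sum of $u(S)$.

Let $U\in\mathcal U(S)$ have level $i$. By (∗∗), all of $U$ is within $15\cdot2^i$ of a point on an arc of level at least $i$. This arc lies on some path $\pi(d)$.

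We have $\operatorname{lev}(d)<j$, since otherwise (∗∗) would put $U$ within $25\cdot2^j$ of $\Gamma_j$. We also have $\operatorname{lev}(d)\le i+3$, since otherwise $U$ would lie in a larger hot cell of $d$, contradicting its maximality. So the arc has level in $[i,i+3]$. Each arc serves only $O(1)$ cells $U$ in this way, and the distinct cells $U$ therefore have total side $O(\operatorname{len}G)$.

It remains to show that $U$ is counted for $O(1)$ stray cells. Suppose $U\in\mathcal U(S)\cap\mathcal U(S')$, where $S,S'$ are stray of levels $j$ and $j'\le j-3$. All of $U$ is within $212\cdot2^{j'}$ of a point on a path $\pi(d')$ of level at least $j'+8$. So $U$ lies in a larger hot cell of $d'$.

Since $U\in\mathcal U(S)$, this forces $\operatorname{lev}(d')\ge j$. Then (∗∗) gives $\operatorname{dist}(U,\Gamma_j)\le(212/8+10)2^j<40\cdot2^j$, a contradiction. ∎

### 6.3 Sweeps

Let $2^{-L}\le\rho\le\rho'$ be powers of two. The triple $(q,\rho,\rho')$ is a *sweep* if:

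- $q$ lies on an arc that reaches distance $\rho$ from $q$; and
- some connected part $A$ of an arc lies at distance between $\rho$ and $\rho'$ from $q$, and subtends an angle of at least $\delta$ at $q$.

Go through the sweeps in order of decreasing $\rho$. Select $(q,\rho,\rho')$ unless an already selected $(q^*,\rho^*,\cdot)$ has $\rho^*\le8\rho'$ and $|q-q^*|\le2\rho^*$. Each selected sweep gives the mark $(q,\rho)$. Thus every sweep has a mark $(q^*,\rho^*)$ with
$$\rho\le\rho^*\le8\rho'\qquad\text{and}\qquad|q-q^*|\le2\rho^*.\tag{7}$$

**Claim 6.2.** *The selected sweeps satisfy $\sum\rho=O(\operatorname{len}G)$.*

*Proof.* Measure lines by direction and offset. Given a sweep, follow the arc from $q$ until it reaches distance $\delta\rho/10$. Take an interval of $\delta$ directions subtended by $A$. Consider the lines that meet this short part of the arc and have direction in the middle third of the interval.

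These lines have measure $\Omega(\delta^3\rho)$. Each of them meets $A$, because $A$ has points on both sides of it. We say that the sweep *counts* on these lines.

Let $\Gamma$ be the union of all arcs. By Crofton's formula, the integral of $|\ell\cap\Gamma|$ over lines $\ell$ is $2\operatorname{len}(\Gamma)$. So it suffices to show that at most $O(|E|)$ selected sweeps count on a line that meets $\Gamma$ in a finite set $E$.

For each such sweep $(q_i,\rho_i,\rho_i')$, choose $a_i\in E$ within $\delta\rho_i/10$ of $q_i$. Let $b_i$ be the nearest point of $E$ at distance at least $\rho_i/2$ from $a_i$. Since the line meets $A$, the distance $g_i=|a_i-b_i|$ lies in $[\rho_i/2,2\rho_i']$.

Fix a power of two $g$, and let $n(g)$ be the number of these sweeps with $g_i\in[g,2g)$. Suppose $i$ and $l$ are two of them, with $i$ selected first. Then $\rho_i<4g\le8\rho_l'$, so the selection rule gives $|q_i-q_l|>2\rho_i$. Hence $|a_i-a_l|\ge\rho_i/2$, and the choice of $b_i$ gives $|a_i-a_l|\ge g$. We can therefore keep at least $n(g)/10$ of these sweeps whose points $a_i$ are $10g$ apart.

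Let $\nu(g)$ be the largest size of a subset of $E$ with all distances at least $g$. Take a set that attains $\nu(8g)$. For each sweep we kept, one of $a_i,b_i$ is at distance at least $g/2$ from this set. Otherwise the set would contain two points less than $3g$ apart. Adding these points shows that
$$\nu(g/2)\ge\nu(8g)+n(g)/10 .$$
Summing over $g$ gives $\sum_gn(g)\le40|E|$. ∎

### 6.4 Conclusion of the Proof

Let $p,r_0,r',r_1$ be as in the lemma. By (∗∗), $p$ is within $11r'$ of an arc $\gamma$ of some level $i\ge\log r'$. The mark of $\gamma$ is within $12\cdot2^i$ of $p$, so $2^i>\Lambda r_1$. Any other arc whose level exceeds $\log(\Lambda r_1)$ is at distance at least $9\Lambda r_1$ from $\gamma$.

**Dense points approach $\gamma$.** Let $r_0\le2^j\le r_1$ and $|p-p'|\le\Lambda2^j/2$. Suppose that the level-$j$ cell of $p'$ is dense and that $\operatorname{dist}(p',\gamma)\le104\cdot2^j$. We claim that $\operatorname{dist}(p',\gamma)\le52\cdot2^j$.

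The cell is not stray, because its mark would be too close to $p$. Since $\gamma\subseteq\Gamma_{j+8}$, some arc of level $i'\ge j$ is within $52\cdot2^j$ of $p'$. The mark of that arc is within $\Lambda2^{i'}$ of $p$, so $2^{i'}>\Lambda r_1$. The arc is within $156r_1$ of $\gamma$, so it is $\gamma$. This proves the claim.

Apply the claim repeatedly to $p$, from scale $r'$ down to $r_0$. We get a point $q\in\gamma$ within $52r_0$ of $p$.

Now let $p'$ be as in the lemma, and put $\rho=|p-p'|$. Apply the claim to $p'$, from scale about $\rho$ down to scale about $\delta\rho/52$. We get a point $q'\in\gamma$ within $\delta\rho$ of $p'$. Also $|p-q|\le\delta\rho$.

**One branch of $\gamma$ is straight.** The arc $\gamma$ has diameter at least $\Lambda r_1/(4K)\ge8r_1$. So it has a subarc $A$ that crosses the annulus of radii $r_0$ and $r_1$ around $q$ and stays within it.

If $A$ subtended an angle of $\delta$ at $q$, then $(q,r_0,r_1)$ would be a sweep. By (7), there would be a mark with $\rho^*\in[r_0,8r_1]$ within $54\rho^*$ of $p$, which is excluded. So all directions from $q$ to $A$ are within $\delta$ of one unit vector $w$. This vector does not depend on $p'$.

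**The point $q'$ is close to that line.** Let $A'$ be a subarc of $A$ that crosses the annulus of radii $\delta\rho$ and $\rho/4$ around $q$ and stays within it. It lies at distance between $\rho/2$ and $2\rho$ from $q'$. Its ends are within $\delta\rho$ of $q$ and of $q+\rho w/4$.

Let $\theta$ be the angle between $q'-q$ and $w$. By the law of sines, the segment from $q$ to $q+\rho w/4$ subtends an angle of at least $(\sin\theta)/6$ at $q'$. So $A'$ subtends at least $(\sin\theta)/6-4\delta$.

If $\sin\theta\ge30\delta$, we obtain a sweep at $q'$ whose two scales lie in $[\rho/4,4\rho]$. By (7), there is then a mark with $\rho^*\in[\rho/4,32\rho]$ within $10\rho^*$ of $p$, which is again excluded.

Hence $\sin\theta<30\delta$, and the line $pp'$ makes an angle of at most $40\delta=\beta/20$ with $w$. ∎

## 7 Conclusions and Future Directions

For fixed $\varepsilon$, planar Steiner forest with any number of demands can be estimated within $1+\varepsilon$ in polylogarithmic space, just as MST can. Several questions remain.

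Can the exponent of $\log\Delta$ be made independent of $\varepsilon$? Nonadaptive estimation of the longest increasing subsequence needs an exponent that grows as $\varepsilon\to0$ [NV21], so a similar barrier may exist here. It would also be valuable to reduce the query time to polylogarithmic.

Does Theorem 1.1 hold when the two points of a pair arrive separately? We use their joint arrival only to maintain the counters of Section 4.1, so it would suffice to obtain a comparable rounded instance in another way.

Finally, we use planarity in Lemma 3.1, and whenever we replace part of a network by the boundary of a square. Higher dimensions would need substitutes for both.

## A Technical Lemmas

*Proof of Lemma 3.1.* Start with an optimal forest $G$, viewed as a plane graph. Process the demands by increasing length. Suppose $d$ is not connected inside the disk of radius $K|d|$ around $s_d$. *Repair* it as follows: go through the maximal parts of the segment $s_dt_d$ that lie outside $G$, and add each part whose ends are not yet connected inside the disk. This costs at most $|d|$.

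Since $s_d$ and $t_d$ were already connected, some added part closes a cycle and so splits a face. Whenever an added part splits a face, both new faces extend outside the disk. Otherwise the boundary of one of them would connect the ends of that part inside the disk. So both faces have diameter at least $(K-1)|d|$.

We can therefore maintain an assignment of the repaired demands to distinct bounded faces, in which the face of $d$ has diameter at least $(K-1)|d|$. When a face that carries a demand is split, that demand is no longer than the current one. It keeps one of the two faces, and the other is free. Splitting any other face also creates a free bounded face.

The boundary of a bounded face has length at least twice its diameter, and each edge borders at most two faces. Summing over the repaired demands,
$$(K-1)\sum|d|\le\operatorname{len}(G)\le\mathrm{SF}(I)+\sum|d| .$$
Hence $\sum|d|\le\mathrm{SF}(I)/(K-2)\le\varepsilon\,\mathrm{SF}(I)$. ∎

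*Proof of Lemma 3.2.* Let $\rho(z)=\operatorname{dist}(z,X)$ and $b=e^{4/\varepsilon}$. Choose $t$ uniformly in $[0,1)$, and put $\rho_i=b^{\,i+t-1}/4$ for $i\ge0$.

Cut $G$ at all points where $\rho(z)$ equals some $\rho_i$. Cut the part with $\rho_i<\rho(z)<\rho_{i+1}$ further along a randomly shifted grid of side $8\rho_{i+1}/\varepsilon$.

Since $\rho$ is 1-Lipschitz, the expected sum of $\rho(z)$ over cuts of the first kind is at most $\operatorname{len}(G)/\ln b=\varepsilon\operatorname{len}(G)/4$. The same bound holds for cuts of the second kind. Fix an outcome for which the total is at most $\varepsilon\operatorname{len}(G)/2$ and each cut lies on at most two of the resulting components.

Extend each component by a segment from each of its cuts to the nearest point of $X$. These points of $X$ are its vertices. The added length is at most $\varepsilon\operatorname{len}(G)$. Discard the components with fewer than two vertices. These include all components with $\rho(z)<\rho_0$, because $\rho_0<1/4$.

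A hyperedge from the range $(\rho_i,\rho_{i+1})$ has diameter $\Theta(\rho_i)$. Each of its vertices is attached by its own segment of length at least $\rho_i$, which gives item 1. A path of $G$ passes through a sequence of components in which consecutive ones share a cut, and hence a vertex. This gives item 2. ∎
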